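\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\px{\partial_x}
\newcommand\pt{\partial_t}
\newcommand\pp{\boldsymbol{\phi}}
\newcommand\HH{\boldsymbol{H}}
\newcommand\uu{\boldsymbol{u}}
\newcommand\vv{\boldsymbol{v}}
\newcommand\ww{\boldsymbol{w}}
\newcommand\ab{\boldsymbol{a}}
\newcommand\bb{\boldsymbol{b}}
\newcommand\ee{\mathbf{e}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
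\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sW{\mathscr{W}}
\DeclareMathOperator\sech{sech}

\title[Kinks in generic scalar field models]{Asymptotic stability of kinks in generic (1+1)-scalar field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider kinks of the equation
\[
\pt^2\phi-\px^2\phi+W'(\phi)=0,\quad (t,x)\in\R\times\R .
\]
We prove that for an open and dense set of smooth potentials $W$, the kink is asymptotically stable at every speed, under all small perturbations in the energy space. The proof goes through a sufficient condition that allows any number of internal modes and Fermi golden rules of any order, and involves neither symmetry nor repulsivity. With one internal mode, no threshold resonance and no harmonic at a threshold, the golden rule can be dropped: the kink is asymptotically stable if and only if it is not a limit of nontrivial time-periodic solutions. Kinks with a threshold resonance, such as the $\phi^4$ kink, are not covered, but all the other kinks close to the $\phi^4$ kink are.
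\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{General setting}
We study the long time behavior of solutions close to a kink for the equation
\begin{equation}\label{eq:W}
\pt^2\phi-\px^2\phi+W'(\phi)=0,\quad (t,x)\in\R\times\R,
\end{equation}
where
\begin{equation}\label{on:W}
\begin{cases}
W:\R\to[0,\infty)\text{ is of class }\cC^3,\quad W>0\text{ on }(\zeta_-,\zeta_+),\\
W(\zeta_\pm)=0,\quad W''(\zeta_\pm)=\omega_\pm^2\text{ with }\omega_\pm>0.
\end{cases}
\end{equation}
Let $\omega=\min(\omega_-,\omega_+)$. The kink $H$ is the solution of $H'=\sqrt{2W(H)}$ with range $(\zeta_-,\zeta_+)$. It is unique up to translation and approaches its limits exponentially fast. For $|c|<1$ set
\[
\gamma=(1-c^2)^{-\frac12},\quad H_c(x)=H(\gamma x),\quad \HH_c=(H_c,-cH_c'),\quad \HH=\HH_0 .
\]
We write $\pp=(\phi,\pt\phi)=(\phi_1,\phi_2)$, so that $\HH_c(x-ct)$ is a solution. The energy and the momentum
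\[
\cE[\pp]=\int\tfrac12\phi_2^2+\tfrac12(\px\phi_1)^2+W(\phi_1),\qquad \cP[\pp]=\int\phi_2\,\px\phi_1
\]
are conserved. As in Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV}, perturbations in $H^1\times L^2$ are measured by
\[
\|\vv\|_c^2=\gamma^{-1}\|\px v_1\|_{L^2}^2+\gamma\|v_1\|_{L^2}^2+\gamma\|v_2+c\,\px v_1\|_{L^2}^2\geq\|v_1\|_{L^\infty}^2,
\]
and $\|\cdot\|_{c,R}$ is the same norm restricted to $|x|<R$.

We use orbital stability in the following form \cite[Theorem 1, \S2.8 and \S3.2]. There exist $\delta_*,C>0$, independent of $c_0$, such that if $\delta=\|\pp^{in}-\HH_{c_0}\|_{c_0}\leq\delta_*$, then the solution with $\pp(0)=\pp^{in}$ is global and, for some $\cC^1$ function $y$ and all $t$,
\begin{equation}\label{orbital}
\|\pp(t,\cdot+y(t))-\HH_{c_0}\|_{c_0}+\gamma_0^2|\dot y(t)-c_0|+\gamma_0|y(0)|\leq C\delta .
\end{equation}

\subsection{Main results}
The notion of stability is that of \cite{KMMV}.

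\begin{definition}[Asymptotic stability]\label{def:1}
We say that $H$ is \emph{asymptotically stable} if every $c_0\in(-1,1)$ admits a radius $\delta_0>0$ with the following property. Whenever $\delta=\|\pp^{in}-\HH_{c_0}\|_{c_0}\leq\delta_0$, there are $c_\pm\in(-1,1)$ and $y\in\cC^1(\R)$ such that, for all $R>0$,
\[
\dot y(t)\to c_\pm\quad\text{and}\quad\|\pp(t,\cdot+y(t))-\HH_{c_\pm}\|_{c_\pm,R}\to0\quad\text{as }t\to\pm\infty .
\]
\end{definition}

By \cite[Theorem 2]{KMMV}, this holds when the transformed potential $V=-W(\log W)''$ is not constant and satisfies the repulsivity condition $(\phi-\zeta_0)V'(\phi)\leq0$ on $(\zeta_-,\zeta_+)$, for some $\zeta_0\in[\zeta_-,\zeta_+]$. It fails for the sine-Gordon kink, which is a limit of \emph{wobbling kinks}, that is, of non stationary time-periodic solutions with values in $\HH+H^1\times L^2$; see \cite{Se}. Our main result says that such a failure is exceptional.

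Fix $\zeta_-<\zeta_+$. Let $\sW$ be the set of $\cC^\infty$ potentials satisfying \eqref{on:W}, with the topology given by the seminorms of $\cC^k([\zeta_-,\zeta_+])$, $k\geq0$.

\begin{theorem}[Generic asymptotic stability]\label{th:1}
The kink is asymptotically stable for every $W$ in an open and dense subset $\mathscr G$ of $\sW$. Moreover, any $W\in\sW$ is a limit of elements of $\mathscr G$ that differ from $W$ only on compact subsets of $(\zeta_-,\zeta_+)$.
\end{theorem}

The set $\mathscr G$ is explicit. The operator $L=-\px^2+W''(H)$ has essential spectrum $[\omega^2,\infty)$ and finitely many simple eigenvalues $\lambda_j^2$, where
\[
0=\lambda_0<\lambda_1<\dots<\lambda_n<\omega .
\]
Let $Y_j$ be real normalized eigenfunctions. Then $Y_0$ is a multiple of $H'$, and $Y_1,\dots,Y_n$ are the \emph{internal modes}. Set
\[
\lambda=(\lambda_1,\dots,\lambda_n),\qquad \cN=\{\alpha\in\N^n:\alpha\cdot\lambda<\omega\},
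\]
and let $\cM$ be the finite set of minimal elements of $\N^n\setminus\cN$ for the componentwise order. Let $(\ee_j)$ be the canonical basis and $\psi_{\ee_j}=Y_j$. For $|\alpha|\geq2$, define by induction
\begin{equation}\label{def:G}
\begin{aligned}
G_\alpha&=\sum_{k\geq2}\frac{W^{(k+1)}(H)}{k!}\sum_{\substack{\alpha^1+\dots+\alpha^k=\alpha\\ \alpha^i\neq0}}\psi_{\alpha^1}\cdots\psi_{\alpha^k}&&(\alpha\in\cN\cup\cM),\\
\psi_\alpha&=-\left(L-(\alpha\cdot\lambda)^2\right)^{-1}G_\alpha&&(\alpha\in\cN).
\end{aligned}
\end{equation}
The inverses exist under the second of the following hypotheses, and $\mathscr G$ is the set of $W\in\sW$ satisfying all three.
\begin{description}
\item[(H1) No threshold resonance] The equation $Lg=\omega^2g$ has no bounded solution $g\neq0$.
\item[(H2) Distinct frequencies] The numbers $\alpha\cdot\lambda$, $\alpha\in\cN\cup\cM$, are pairwise distinct and different from $\omega$.
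\item[(H3) Fermi golden rule] For each $\mu\in\cM$, the equation $Lg=(\mu\cdot\lambda)^2g$ has a bounded solution $g_\mu$ with $\int G_\mu g_\mu\neq0$.
\end{description}
If $n=0$, then (H2) and (H3) are void and we set $N=1$. Otherwise, $N=\lfloor\omega/\lambda_1\rfloor+1$.

\begin{theorem}[Sufficient condition]\label{th:2}
Assume \eqref{on:W} and {\rm(H1)--(H3)}, with $W$ smooth if $n\geq1$. Then $H$ is asymptotically stable, and $\delta_0$ can be taken independent of $c_0$. Moreover, there is a $\cC^1$ function $c$ with limits $c_\pm$ such that, for $C$ depending on $c_0$ and $R$,
\begin{gather}
|y(0)|+|\dot y(t)-c_0|+|c(t)-c_0|\leq C\delta,\label{bd:yc}\\
\int_\R\|\pp(t,\cdot+y(t))-\HH_{c(t)}\|_{c_0,R}^{2N}\,dt\leq C\delta^2 .\label{bd:int}
\end{gather}
\end{theorem}

This contains \cite[Theorem 2]{KMMV}; see \S\ref{S:V}. In two situations we obtain equivalences.

\begin{theorem}[Necessary and sufficient conditions]\label{th:3}
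Assume \eqref{on:W}.
\begin{enumerate}
\item Suppose that $W$ is smooth, {\rm(H1)} holds, $n=1$ and $\omega_\pm/\lambda_1\notin\N$. Then $H$ is asymptotically stable if and only if some neighborhood of $\HH$ in $\HH+H^1\times L^2$ contains no initial data of a wobbling kink.
\item Estimates \eqref{bd:yc}--\eqref{bd:int} hold with $c_0=0$ and $N=1$, for all small data and suitable $y,c$, if and only if $n=0$ and {\rm(H1)} holds.
\end{enumerate}
\end{theorem}

One would like to remove (H1) from such statements and, above all, to prove the conjectured asymptotic stability of the $\phi^4$ kink, for which (H1) fails. We do not achieve this. We do prove that (H1) alone is sufficient in a neighborhood of the $\phi^4$ potential (Theorem~\ref{th:4}).

\subsection{References}
Orbital stability goes back to \cite{HPW}. Asymptotic stability in weighted spaces was proved in \cite{KK1,KK2} for potentials that are quadratic to high order at the wells, and in \cite{CL} for the sine-Gordon equation. In the energy space, odd perturbations were treated in \cite{KMM1} for the $\phi^4$ kink, in \cite{KM} for one internal mode and in \cite{CM1} for several. The last two papers assume a form of repulsivity. For a threshold resonance, \cite{PP} gives estimates over exponentially long times.

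Without symmetry, the closest works are \cite{KMMV}, whose condition excludes internal modes, and the recent paper of Chen, Li and Yang \cite{CLY}. The latter proves asymptotic stability for one internal mode with $\lambda_1>\omega/2$, under (H3) and a repulsivity condition that implies (H1). It also reports an independent preprint of Kowalczyk and Martel on moving kinks with several internal modes. We have not seen that preprint; Theorem~\ref{th:2} presumably overlaps with it, and no priority is claimed for the overlap.

We know of no earlier version of Theorem~\ref{th:1} or Theorem~\ref{th:3}(1). The nonlinear Fermi golden rule originates in \cite{Si,SW}. Its genericity is proved in \cite{BC} for Klein--Gordon equations with an external potential, where the nonlinearity can be changed without changing the linear operator. For kinks this is impossible, since $L$ determines $W$ on $[\zeta_-,\zeta_+]$. We use instead a hodograph transformation, together with the needle variations of optimal control theory.

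Several tools in the proof of Theorem~\ref{th:2} are borrowed. The virial functional for a moving kink and the treatment of its cubic term come from \cite{KMM2,KMMV}. The approximate solutions of \S\ref{S:profile} are a version of the refined profiles of Cuccagna and Maeda \cite{CM1}, who also replaced the second virial estimate by a smoothing estimate \cite{CM2}. The functional of \S\ref{S:third} is that of \cite{KM,CM1}. Our use of the center of energy is a variant of the correction of the speed by the momentum in \cite{CLY}, which is inspired by \cite{Ma}.

\section{Modulation around the kink family}
Changing $\phi(t,x)$ into $-\phi(t,-x)$ if necessary, we assume $\omega=\omega_-\leq\omega_+$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and norm of $L^2(\R)$, and by $\Pi$ the orthogonal projection on the span of $Y_0,\dots,Y_n$. Recall that $L=U^*U$, where $U=\px-H''/H'$. Fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set $\chi_A=\chi(\cdot/A)$.

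\subsection{Reduction to small speeds}
\begin{lemma}\label{le:boost}
If the property in Definition~\ref{def:1} holds for $c_0=0$, then it holds for all $c_0$, with a uniform $\delta_0$. Estimates \eqref{bd:yc}--\eqref{bd:int} also extend from $c_0=0$ to all $c_0$.
\end{lemma}
\begin{proof}
Let $\tilde\phi(t,x)=\phi(\gamma_0(t+c_0x),\gamma_0(x+c_0t))$. By d'Alembert's formula, $\phi$ is the sum of a $\cC^1$ function and of two $H^1_{\rm loc}$ functions of $x\pm t$. This structure is Lorentz invariant, so $\tilde\pp$ is a solution in $\cC(\R,H^1_{\rm loc}\times L^2_{\rm loc})$.

Since $W\geq0$, the energy flux of $\tilde\phi$ through null lines is nonnegative. Integrate its energy current over triangles bounded by a null line and by the lines $\{t=0\}$ of the two frames. This gives
\[
\cE[\tilde\pp(0)]\leq\gamma_0(\cE+c_0\cP)[\pp^{in}]\leq\cE[\HH]+C\delta^2 .
\]
The last bound is uniform in $c_0$. Indeed, $\HH_{c_0}$ is a critical point of $\gamma_0(\cE+c_0\cP)$, with critical value $\cE[\HH]$, and the remainder in the expansion at this point is at most $C\|\pp^{in}-\HH_{c_0}\|_{c_0}^2$. Next, \eqref{orbital} yields
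\[
\tilde\phi(0,x)=H\big(x+O(\delta(1+|x|))\big)+O(\delta)=H(x)+O(\delta).
\]
Hence $v=\tilde\phi(0)-H$ belongs to $H^1$, and $\|v\|_{L^\infty}+|\langle v,Y_0\rangle|\leq C\delta$. Expanding the energy and using $\|v\|_{H^1}^2\leq C\langle Lv,v\rangle+C\langle v,Y_0\rangle^2$, we get $\|\tilde\pp(0)-\HH\|_0\leq C\delta$, uniformly in $c_0$.

Let $\tilde y$ be given by the case $c_0=0$. Define $y$ by
\[
t=\gamma_0(s+c_0\tilde y(s)),\qquad y(t)=\gamma_0(\tilde y(s)+c_0s).
\]
To a speed $\tilde c$ associate $c=(c_0+\tilde c)/(1+c_0\tilde c)$; this is also the relation between $\dot{\tilde y}(s)$ and $\dot y(t)$. Apply d'Alembert's formula and Gronwall's lemma to the difference between $\tilde\phi$ and an exact kink. For small $\tilde c$, we find
\[
\|\pp(t,\cdot+y(t))-\HH_c\|_{c_0,R}\leq C\|\tilde\pp(s,\cdot+\tilde y(s))-\HH_{\tilde c}\|_{0,R'},
\]
where $C$ and $R'$ depend on $c_0$ and $R$. All the assertions follow.
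\end{proof}

From now on $c_0=0$. By time reversal, we only consider $t\geq0$.

\subsection{Linearized operator around the static kink}
For $\tau\geq0$, let $k_\pm=(\tau^2-\omega_\pm^2)^{1/2}\in[0,\infty)\cup i(0,\infty)$. Let $J_\pm(x,\tau)$ be the Jost solutions of $LJ=\tau^2J$, asymptotic to $e^{\pm ik_\pm x}$ at $\pm\infty$, and let $d(\tau)=J_-J_+'-J_-'J_+$. The following standard facts come from the Volterra equations on each half-line; see \cite{DT}. The functions $J_\pm,J_\pm'$ are continuous in $(x,\tau)$ and smooth in $\tau\neq\omega_\pm$. Moreover,
\[
|J_\pm|+(1+\tau)^{-1}|J_\pm'|\leq C_R\ \text{ for }\pm x\geq-R,\qquad d(\tau)=2i\tau+O(1)\ \text{ as }\tau\to\infty .
\]
The zeros of $d$ in $[0,\omega)$ are the $\lambda_j$, and (H1) means $d(\omega)\neq0$. For $\tau>\omega$ we have $d(\tau)\neq0$, because the constant $\operatorname{Im}(\bar JJ')$ is negative for $J_-$ and nonnegative for $J_+$. For such $\tau$, the real and imaginary parts of $J_+$ span the bounded solutions. Thus (H3) reads
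\begin{equation}\label{def:Gamma}
\Gamma_\mu:=\int G_\mu(x)J_+(x,\mu\cdot\lambda)\,dx\neq0\quad\text{for all }\mu\in\cM .
\end{equation}

\begin{lemma}\label{le:res}
Assume {\rm(H1)}. Let $\tau\in\R$, and let $v\in H^1$ and $h_0,h_1,h_2\in L^2$ have compact support and satisfy $(L-\tau^2)v=\tau h_0+h_1'+h_2$. Then
\[
\|v\|_{L^2(-R,R)}\leq C_R\Big(\sum_i\|h_i\|_{L^1}+\|h_1\|+\|\Pi v\|\Big),
\]
where $C_R$ depends neither on $\tau$ nor on the supports.
\end{lemma}
\begin{proof}
We may assume $\tau\geq0$. Fix $\tau_0\in(\lambda_n,\omega)$. For $\tau\leq\tau_0$, the spectral theorem gives $\|(1-\Pi)v\|_{H^1}\leq C\|(L-\tau^2)v\|_{H^{-1}}$, and $L^1\subset H^{-1}$. For $\tau\geq\tau_0$ we have $|d(\tau)|\geq(1+\tau)/C$. Since $v$ has compact support, $h=(L-\tau^2)v$ satisfies
\[
-d(\tau)v(x)=J_+(x)\int_{-\infty}^xJ_-h+J_-(x)\int_x^\infty J_+h .
\]
We integrate the term $h_1'$ by parts, the boundary terms at $x$ cancel, and the bounds on $J_\pm,J_\pm'$ give the result.
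\end{proof}

\subsection{Approximate wobbling kinks}\label{S:profile}
Let $z\in\mathbb C^n$ be small. Given real functions $\Lambda_j$ of $|z_1|,\dots,|z_n|$, consider the flow $S_tz=(e^{it\Lambda_j}z_j)_j$ and its generator $\cD=\sum_ji\Lambda_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})$. For a real function $\Psi(z,x)$, set
\[
\cR(z,x)=\cD^2\Psi-\px^2\Psi+W'(\Psi).
\]
Then $\Psi(S_tz,x)$ solves \eqref{eq:W} up to the error $\cR(S_tz,x)$.

\begin{lemma}\label{le:profile}
Assume {\rm(H2)} and set $\cZ(z)=\sum_{\mu\in\cM}|z^\mu|$. There exist $\kappa>0$, real polynomials $\Lambda_j=\lambda_j+O(|z|^2)$ in $|z_1|^2,\dots,|z_n|^2$, and
\[
\Psi=H+\sum_{(\alpha,\beta)\in\cN^2\setminus\{0\}}z^\alpha\bar z^\beta\psi_{\alpha,\beta},\qquad\psi_{\alpha,\beta}=\psi_{\beta,\alpha}\text{ real},\quad\psi_{\alpha,0}=\psi_\alpha,
\]
with the following properties, where $\rho(x)=e^{-\kappa|x|}$. The functions $H'$, $\psi_{\alpha,\beta}$ and their derivatives are $O(\rho^5)$, and
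\begin{equation}\label{eq:res}
\cR=\sum_{\mu\in\cM}(z^\mu+\bar z^\mu)G_\mu+O(|z|\cZ\rho^5),\qquad C^{-1}|z|^N\leq\cZ\leq C|z|^2 .
\end{equation}
\end{lemma}
\begin{proof}
If $n=0$, take $\Psi=H$. Otherwise, write $\Lambda_j=\sum_{\beta+\ee_j\in\cN}\ell_{j,\beta}|z^\beta|^2$, with $\ell_{j,0}=\lambda_j$, and note that
\begin{equation}\label{eq:D}
\cD(z^\alpha\bar z^\beta)=i(\alpha-\beta)\cdot\Lambda\;z^\alpha\bar z^\beta .
\end{equation}
We cancel the Taylor coefficients $\cR_{\alpha,\beta}$ of $\cR$ for $(\alpha,\beta)\in\cN^2$, by induction on the degree. Degree one is settled by $\psi_{\ee_j,0}=\psi_{0,\ee_j}=Y_j$. In higher degree,
\[
\cR_{\alpha,\beta}=\left(L-((\alpha-\beta)\cdot\lambda)^2\right)\psi_{\alpha,\beta}+G_{\alpha,\beta},
\]
with an additional term $-2\lambda_j\ell_{j,\beta}Y_j$ if $\alpha=\beta+\ee_j$, and symmetrically. Here $G_{\alpha,\beta}=G_{\beta,\alpha}$ is real, exponentially decaying and determined by the previous steps. We have $|(\alpha-\beta)\cdot\lambda|<\omega$. If $(\alpha-\beta)\cdot\lambda=\lambda_j$ with $j\geq1$, then $\beta+\ee_j\in\cN$, so $\alpha=\beta+\ee_j$ by (H2). Hence the operator is invertible unless $\alpha-\beta\in\{0,\pm\ee_j\}$.

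For $\alpha=\beta+\ee_j$, we choose $\ell_{j,\beta}$ so that the equation is solvable. For $\alpha=\beta$, we use the identity
\begin{equation}\label{eq:mom}
\int\cR\,\px\Psi=\cD\int\cD\Psi\,\px\Psi .
\end{equation}
By \eqref{eq:D}, its right-hand side contains no monomial $z^\alpha\bar z^\alpha$. By the induction hypothesis, the coefficient of this monomial on the left is $\langle G_{\alpha,\alpha},H'\rangle$. So this equation is solvable too. In all cases the solution decays exponentially with its derivatives.

A monomial with $(\alpha,\beta)\notin\cN^2$ is divisible by $z^\mu$ or $\bar z^\mu$ for some $\mu\in\cM$. It is therefore equal to one of these, with coefficient $G_\mu$ in $\cR$, or it is $O(|z|\cZ)$. Finally, $N\ee_j\notin\cN$ gives $|z|^N\leq C\cZ$, which controls the Taylor remainder of order $N+1$.
\end{proof}

We now apply a Lorentz boost. For small $p=(c,z)$, let
\[
K_p(t,x)=\Psi(S_{\gamma(t-cx)}z,\gamma(x-ct)),\qquad\Phi(p)=(\Phi_1,\Phi_2)=(K_p,\pt K_p)|_{t=0}.
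\]
Then $\Phi(c,0)=\HH_c$, and
\begin{equation}\label{P1}
\parbox{0.82\textwidth}{$\Phi_1$, $\px\Phi_1$, $\Phi_2$ are $\cC^1$ in $(p,x)$; these functions and their first derivatives differ from their values at $p=0$ by $O(|p|\rho^4)$.}
\end{equation}
At $p=0$,
\begin{equation}\label{P2}
\px\Phi=(H',0),\quad\partial_c\Phi=(0,-H'),\quad D_z\Phi\cdot z'=2\sum_j(\operatorname{Re}z_j',-\lambda_j\operatorname{Im}z_j')Y_j .
\end{equation}
Set $\Xi=(i\gamma^{-1}\Lambda_jz_j)_j$ and $\cR_p(x)=\cR(S_{-\gamma cx}z,\gamma x)$. Differentiating the identity $K_{(c,z)}(t+s,x)=K_{(c,S_{s/\gamma}z)}(t,x-cs)$ in $s$, we find
\begin{equation}\label{P3}
-c\,\px\Phi+D_z\Phi\cdot\Xi=\left(\Phi_2,\ \px^2\Phi_1-W'(\Phi_1)+\cR_p\right),\qquad\|\rho^{-3}\cR_p\|\leq C\cZ\leq C|z|^2 .
\end{equation}
More precisely, \eqref{eq:res} gives
\begin{equation}\label{P4}
\cR_p=\sum_{\mu\in\cM}(z^\mu+\bar z^\mu)G_\mu+O(|p|\cZ\rho^4).
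\end{equation}
Until \S\ref{S:third}, only \eqref{P1}--\eqref{P3} are used.

\subsection{Time-dependent modulation}
\begin{lemma}\label{le:mod}
For small $\delta$, there exist $\cC^1$ functions $y$ and $p=(c,z)$ such that
\[
\pp(t,\cdot+y(t))=\Phi(p(t))+\uu(t),\qquad\Pi u_1=\Pi u_2=0,
\]
and $|y(0)|+|\dot y|+|p|+\|\uu\|_0\leq C\delta$. With $f=W'(\Phi_1+u_1)-W'(\Phi_1)$, it holds
\begin{equation}\label{eq:u}
\begin{cases}
\pt u_1=u_2+\dot y\,\px u_1+s_1,& s_1=b_1,\\
\pt u_2=\px^2u_1-f+\dot y\,\px u_2+s_2,& s_2=b_2-\cR_p,
\end{cases}
\end{equation}
where $\bb=(\dot y-c)\px\Phi-\dot c\,\partial_c\Phi-D_z\Phi\cdot(\dot z-\Xi)$. Setting $\ab=(\dot y-c,\dot c,\dot z-\Xi)$, we have
\begin{equation}\label{bd:a}
\begin{gathered}
|\ab|+\|\rho^{-3}s_2\|\leq C\cZ+C\delta\|\rho\uu\|,\\
|s_1|+|\px s_1|+|(1-\Pi)b_2|\leq C\delta(\cZ+\|\rho\uu\|)\rho^4 .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
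The quantities $\langle\phi_i(t,\cdot+y)-\Phi_i(p),Y_j\rangle$ are $\cC^1$ in $(t,y,p)$. By \eqref{P2}, their Jacobian matrix in $(y,p)$ is invertible near the kink. The decomposition follows from \eqref{orbital} and the implicit function theorem, and \eqref{eq:u} follows from \eqref{P3}.

By \eqref{P1}--\eqref{P2}, $\|\Pi\bb\|$ is comparable to $|\ab|$, while $(1-\Pi)\bb$ and $\px(1-\Pi)b_1$ are $O(\delta|\ab|\rho^4)$. Apply $\Pi$ to \eqref{eq:u} and use $|f-W''(H)u_1|\leq C\delta|u_1|$. We get
\[
\|\Pi b_1\|\leq C|\dot y|\,\|\rho\uu\|,\qquad\|\Pi b_2\|\leq C\cZ+C(\delta+|\dot y|)\|\rho\uu\| .
\]
Since $|\dot y|\leq C\delta+|\ab|$ and $\|\rho\uu\|\leq C\delta$, all the estimates follow.
\end{proof}

\section{Asymptotic stability}
\subsection{Outline and notation}
Let $A\geq4/\kappa$ be large, and let $\delta$ be small depending on $A$. Set
\[
\zeta_A(x)=e^{-|x|/A},\qquad X^2=\int\zeta_A^4\left[(\px u_1)^2+A^{-2}u_1^2+A^{-2}u_2^2\right],\qquad\cQ=X^2+\cZ^2 .
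\]
Note that $\|\rho\,\px u_1\|\leq X$ and $\|\rho\uu\|\leq AX$. We prove three estimates, all integrated in time. A virial argument bounds $X$ by $\cZ$ and a local norm of $u_1$. The absence of threshold resonance bounds this local norm by $\cZ$ and a small multiple of $X$. The golden rule bounds $\cZ$ by a small multiple of $X$.

Fix $T\geq2$ and write $\iint$ for $\int_0^T\!\int_\R$. Constants $C$, and those implicit in $O(\cdot)$, do not depend on $A$, $\delta$ or $T$. Constants $C_A$ may depend on $A$. The symbol $\cO$ denotes any quantity such that
\[
|\cO|\leq C_A\delta\Big(\delta+\int_0^T\cQ\Big).
\]

\subsection{Conservation laws and center of energy}
The derivative $\dot c$ can be of size $\cZ$, which is only square integrable in time. We therefore center the virial functional on a curve with a smaller acceleration.

Let $\vv(t,x)=\uu(t,x-y)$ and $\Theta(t,x)=\Phi_1(p)(x-y)$. In this subsection and the next, $f,s_1,s_2$ are also evaluated at $x-y$. Thus $\pt v_1=v_2+s_1$ and $\pt v_2=\px^2v_1-f+s_2$. Set $F=W(\Theta+v_1)-W(\Theta)-W'(\Theta)v_1$ and
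\[
e=\tfrac12v_2^2+\tfrac12(\px v_1)^2+F,\qquad m=v_2\,\px v_1,\qquad q=e-2F .
\]
A direct computation, justified by mollification, gives in the sense of distributions
\begin{equation}\label{laws}
\begin{gathered}
\pt e=\px m+\varepsilon_1,\qquad\pt m=\px q+\varepsilon_2,\\
\pt(v_1v_2)=v_2^2-(\px v_1)^2-v_1f+\px(v_1\px v_1)+\varepsilon_3 .
\end{gathered}
\end{equation}
Here, with $\tilde f=f-W''(\Theta)v_1=O(v_1^2)$,
\begin{gather*}
\varepsilon_1=v_2s_2+\px v_1\,\px s_1+fs_1+\tilde f\,\pt\Theta,\\
\varepsilon_2=s_2\,\px v_1+v_2\,\px s_1+\tilde f\,\px\Theta,\qquad\varepsilon_3=s_1v_2+s_2v_1 .
\end{gather*}
The first derivatives of $\Theta$ are $O(\rho^4(x-y))$. Setting $\cB=\|\rho u_1\|^2+\cZ^2+\cZ X$, we obtain from \eqref{bd:a}
\begin{equation}\label{bd:eps}
\int(1+|x-y|)|\varepsilon_1|\leq C_A\cQ,\qquad\int(1+|x-y|)(|\varepsilon_2|+|\varepsilon_3|)\leq C\cB+C_A\delta\cQ .
\end{equation}

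\begin{lemma}\label{le:center}
There exist $\cC^1$ functions $y_*,c_*$ such that
\[
|y_*-y|\leq C,\qquad|c_*-c|\leq C(|z|+\|\rho\uu\|+\|\rho\,\px u_1\|),\qquad|\dot y_*-c_*|+|\dot c_*|\leq C_A\cQ .
\]
\end{lemma}
\begin{proof}
Let $\bar e,\bar m,\bar q$ be the energy density, momentum density and momentum flux of $\pp$, minus $e,m,q$ respectively. They contain only terms of degree at most one in $\vv$, with coefficients decaying exponentially in $|x-y|$. They satisfy $\pt\bar e=\px\bar m-\varepsilon_1$ and $\pt\bar m=\px\bar q-\varepsilon_2$. Define
\[
\bar E=\int\bar e,\qquad y_*=\bar E^{-1}\int x\bar e,\qquad c_*=-\bar E^{-1}\int\bar m .
\]
Up to $O(|z|+\|\rho\uu\|+\|\rho\,\px u_1\|)$, the integrals of $\bar e$ and $\bar m$ equal $\cE[\HH_c]$ and $\cP[\HH_c]=-c\,\cE[\HH_c]$. Also $\int|x-y||\bar e|\leq C$. This gives the first two bounds. The third follows from \eqref{bd:eps} and
\[
\dot y_*-c_*=-\bar E^{-1}\int(x-y_*)\varepsilon_1,\qquad\dot c_*=\bar E^{-1}\int(\varepsilon_2+c_*\varepsilon_1).\qedhere
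\]
\end{proof}

\subsection{First key estimate}
\begin{proposition}\label{pr:1}
There exists $R_0$, independent of $A$, such that
\[
\int_0^TX^2\leq C\int_0^T\left(\|u_1\|_{L^2(-R_0,R_0)}^2+\cZ^2\right)+\cO .
\]
\end{proposition}
\begin{proof}
Let $\sigma=\operatorname{sgn}$ and $\varphi(x)=\int_0^x\zeta_A^2$. In this proof, $\sigma$, $\zeta_A$ and $\varphi$ are evaluated at $x-y_*(t)$. Set $\gamma_*=\gamma(c_*)$ and
\[
k=\gamma_*^2(\px v_1+c_*v_2),\qquad K=k-A^{-1}\sigma v_1,\qquad M=\int_0^Tv_1^2(t,y_*(t))\,dt .
\]
Each functional below is bounded by $C_A\delta^2$. By Lemma~\ref{le:center}, the terms in its derivative that contain $\dot c_*$ or $\dot y_*-c_*$ are bounded by $C_A\delta^2\cQ$.

\emph{Step 1. Integration by parts.} Let $i\in\{2,3\}$ and $h=\sigma\zeta_A^j$. Then $h'$ is twice the Dirac mass at $y_*$, minus $jA^{-1}\zeta_A^j$. Using $c_*\gamma_*^2v_2=k-\gamma_*^2\px v_1$, we find
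\[
\frac d{dt}\Big(c_*\gamma_*^2\int h|v_1|^i\Big)=i\int hv_1|v_1|^{i-2}k+\int h'|v_1|^i+O(C_A\delta\cQ).
\]
After integration in time,
\[
i\iint\sigma\zeta_A^jv_1|v_1|^{i-2}K+\frac{i-j}A\iint\zeta_A^j|v_1|^i+2\int_0^T|v_1(t,y_*)|^i\,dt=\cO .
\]
Take successively $(i,j)=(2,2)$, $(3,2)$ and $(2,4)$. The Cauchy--Schwarz inequality and $|v_1|\leq C\delta$ give
\begin{gather}
\iint\sigma\zeta_A^2v_1K=-M+\cO,\qquad\iint\zeta_A^2|v_1|^3\leq CA^2\delta\iint\zeta_A^2K^2+\cO,\label{ipp1}\\
A^{-2}\iint\zeta_A^4v_1^2\leq\iint\zeta_A^2K^2+2A^{-1}M+\cO .\label{ipp2}
\end{gather}

\emph{Step 2. Virial identity.} Let
\[
\mathcal I=\gamma_*^4\int\varphi\,(m+c_*e)+\frac{\gamma_*^2}2\int\varphi'v_1v_2 .
\]
We use \eqref{laws} and the identity
\[
q+2c_*m+c_*^2e=\gamma_*^{-4}k^2+\tfrac12\gamma_*^{-2}\left(v_2^2-(\px v_1)^2-2F\right).
\]
Since $|\varphi|\leq|x-y_*|$ and $|c_*|\leq C\delta$, the terms $\varepsilon_i$ are controlled by \eqref{bd:eps}. Hence
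\[
\dot{\mathcal I}=-\int\left(\varphi'k^2+\tfrac12\varphi''v_1k\right)+\frac{\gamma_*^2}2\int\varphi'(2F-v_1f)+O(\cB+C_A\delta\cQ).
\]
The first integrand equals $\zeta_A^2kK=\zeta_A^2K^2+A^{-1}\sigma\zeta_A^2v_1K$, and $|2F-v_1f|\leq C|v_1|^3$. By \eqref{ipp1}, and then by \eqref{ipp2},
\[
\iint\zeta_A^2K^2+\iint\zeta_A^4\left(k^2+A^{-2}v_1^2\right)\leq CA^{-1}M+C\int_0^T\cB+\cO .
\]

\emph{Step 3. Transfer.} Since $|c_*|\leq C\delta$, we have $\iint\zeta_A^4(\px v_1)^2\leq2\iint\zeta_A^4k^2+\cO$. Testing the last identity in \eqref{laws} with $\zeta_A^4$ gives
\[
\iint\zeta_A^4v_2^2\leq C\iint\zeta_A^4\left((\px v_1)^2+v_1^2\right)+C\int_0^T\cB+\cO .
\]
As $|y_*-y|\leq C$, we conclude that $\int_0^TX^2\leq CA^{-1}M+C\int_0^T\cB+\cO$. By the Sobolev inequality, $M\leq C\int_0^T(X^2+\|\rho u_1\|^2)$. By the Hardy inequality with weight $\rho^2$ on $\{|x|>R_0\}$,
\[
\|\rho u_1\|^2\leq C\|u_1\|_{L^2(-R_0,R_0)}^2+Ce^{-\kappa R_0}X^2 .
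\]
It remains to take $R_0$ and $A$ large and to apply Young's inequality to $\cZ X$.
\end{proof}

\subsection{Second key estimate}
We return to the frame of \eqref{eq:u}. The commutator
\begin{equation}\label{comm}
\mathfrak c=2\chi_A'\px u_1+\chi_A''u_1\quad\text{satisfies}\quad\|\mathfrak c\|\leq CA^{-1}X,\quad\|\mathfrak c\|_{L^1}\leq CA^{-\frac12}X .
\end{equation}

\begin{proposition}\label{pr:2}
Under {\rm(H1)},
\[
\int_0^T\|u_1\|_{L^2(-R_0,R_0)}^2\leq C\int_0^T\left(\cZ^2+A^{-1}X^2\right)+\cO .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:u}, $(\pt^2+L)u_1=\pt F_0+\px F_1+F_2+s_2$, where
\[
F_0=\dot y\,\px u_1+s_1,\qquad F_1=\dot yu_2,\qquad F_2=W''(H)u_1-f .
\]
These functions satisfy $\|F_i\|_{L^2(-2A,2A)}^2\leq C_A\delta^2\cQ$. Let $\theta(t)\in[0,1]$ be supported in $[0,T]$ and equal to $1$ on $[1,T-1]$, with $|\dot\theta|+|\ddot\theta|\leq C$. Then $w=\theta\chi_Au_1$ solves
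\[
(\pt^2+L)w=\pt h_0+\px h_1+h_2+\theta\chi_As_2,
\]
with $h_0=\chi_A(\theta F_0+2\dot\theta u_1)$, $h_1=\theta\chi_AF_1$ and
\[
h_2=\chi_A(\theta F_2-\dot\theta F_0-\ddot\theta u_1)-\theta\chi_A'F_1-\theta\mathfrak c .
\]
Take the Fourier transform in time, apply Lemma~\ref{le:res} at each frequency, and use Plancherel's theorem. The $h_i$ are supported in $|x|\leq2A$, so
\[
\int_\R\|w\|_{L^2(-R_0,R_0)}^2\leq C\int_0^T\Big(A\sum_i\|h_i\|^2+\|\rho^{-1}s_2\|^2+\|\Pi w\|^2\Big).
\]
Since $\Pi u_1=0$, we have $\|\Pi w\|\leq CAe^{-\kappa A}X$. We conclude by \eqref{bd:a} and \eqref{comm}. The two end intervals contribute at most $C\delta^2$.
\end{proof}

\subsection{Third key estimate}\label{S:third}
\begin{proposition}\label{pr:3}
Under {\rm(H2)} and {\rm(H3)},
\begin{equation}\label{eq:third}
\int_0^T\cZ^2\leq CA^{-\frac12}\int_0^T\cQ+\cO .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mu\in\cM$ and $\tau_\mu=\mu\cdot\lambda$. Since $|\mu|\geq2$, \eqref{bd:a} gives
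\begin{equation}\label{eq:zmu}
\frac d{dt}z^\mu=i\tau_\mu z^\mu+O(\delta^2\cZ+\delta|\ab|)=i\tau_\mu z^\mu+O(C_A\delta\cQ^{\frac12}).
\end{equation}
Let $I_\mu=\int\chi_Ag_\mu(u_2+i\tau_\mu u_1)$. By \eqref{eq:u} and $Lg_\mu=\tau_\mu^2g_\mu$,
\[
\dot I_\mu=i\tau_\mu I_\mu-\int g_\mu\mathfrak c+\int\chi_Ag_\mu(\Pi b_2-\cR_p)+O(C_A\delta\cQ^{\frac12}).
\]
As $\int g_\mu Y_j=0$, the term containing $\Pi b_2$ is $O(e^{-\kappa A}|\ab|)$. Thus, by \eqref{P4}, \eqref{comm} and \eqref{eq:zmu},
\[
\frac d{dt}(\bar z^\mu I_\mu)=-\sum_{\nu\in\cM}\bar z^\mu(z^\nu+\bar z^\nu)\int G_\nu g_\mu+O\big((A^{-\frac12}+C_A\delta)\cQ\big).
\]
Let $P$ be one of the products $\bar z^\mu z^\nu$, $\bar z^\mu\bar z^\nu$ other than $|z^\mu|^2$. By \eqref{eq:zmu} and (H2), $\dot P=i\tau P+O(C_A\delta\cQ)$ with $\tau\neq0$, so $\int_0^TP=\cO$. The coefficient of $|z^\mu|^2$ is nonzero by (H3). We integrate in time and sum over $\mu$.
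\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{th:2}}\label{S:end}
The three propositions give $\int_0^T\cQ\leq CA^{-1/2}\int_0^T\cQ+\cO$. Fix $A$ large, then take $\delta$ small and let $T\to\infty$. We obtain
\begin{equation}\label{final}
\int_0^\infty\cQ\leq C\delta^2 .
\end{equation}
Let $\mathcal L=\|\rho\uu\|^2+\|\rho\,\px u_1\|^2$. By \eqref{eq:u} and \eqref{bd:a}, $\mathcal L+|\dot{\mathcal L}|\leq C\cQ$, so $\mathcal L\to0$. Since $\dot z$ is bounded, \eqref{final} also gives $\cZ\to0$. As $\cZ$ vanishes only at $z=0$, it follows that $z\to0$.

By Lemma~\ref{le:center}, $c_*$ has a limit $c_+$, and $c\to c_+$. By \eqref{bd:a}, $\dot y\to c_+$. Finally,
\[
\|\pp(t,\cdot+y)-\HH_c\|_{0,R}\leq C_R\big(|z|+\mathcal L^{\frac12}\big).
\]
This proves the local convergence. It also proves \eqref{bd:int}, because $|z|^N\leq C\cZ$. Estimate \eqref{bd:yc} is part of Lemma~\ref{le:mod}, and Lemma~\ref{le:boost} completes the proof.

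\section{Perturbations of the potential}
In this section we show that $\mathscr G$ is open and dense, which proves Theorem~\ref{th:1}.

\subsection{Openness}\label{S:open}
Let $\tilde W\to W$ in $\sW$, and normalize the kinks by their value at $0$. Then $\tilde H\to H$ uniformly, with uniform exponential bounds. Hence $\tilde W^{(k)}(\tilde H)\to W^{(k)}(H)$ uniformly for each $k$. By the Volterra equations, the Jost solutions and their derivatives in $x$ converge locally uniformly in $(x,\tau)$.

If $W$ satisfies (H1), then $\tilde d$ has no zero in a fixed neighborhood of $\omega$. Thus (H1) persists. By norm resolvent convergence, $n$ is locally constant, and $\lambda_j$ and $Y_j\in H^2$ vary continuously. If $W$ also satisfies (H2), then (H2) persists with the same sets $\cN$ and $\cM$. By induction, $\tilde\psi_\alpha\to\psi_\alpha$ in $H^2$ and $\tilde G_\mu\to G_\mu$ in $L^1$. The functions $\tilde J_+(\cdot,\mu\cdot\tilde\lambda)$ are uniformly bounded, because $\mu\cdot\lambda>\omega_-$. So each condition $\Gamma_\mu\neq0$ persists.

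\subsection{The linear conditions}
\begin{lemma}\label{le:lin}
Let $W\in\sW$. After an arbitrarily small perturbation, compactly supported in $(\zeta_-,\zeta_+)$, {\rm(H1)} holds and $\nu\cdot\lambda\notin\{0,\omega_-,\omega_+\}$ for all nonzero $\nu\in\mathbb Z^n$.
\end{lemma}
\begin{proof}
If $Lg=\tau^2g$, then $\xi=-g/H'$ and $\sigma=H'Ug$, as functions of $\phi=H(x)$, solve
\[
\partial_\phi\xi=-(2W)^{-\frac32}\sigma,\qquad\partial_\phi\sigma=\tau^2(2W)^{\frac12}\xi .
\]
In these variables $d=\xi_+\sigma_--\xi_-\sigma_+$. Let $W_\theta=(1+\theta\eta)^2W$, with $\eta\in\cC_c^\infty(\zeta_-,\zeta_+)$. Up to nonzero factors, $(\xi_\pm,\sigma_\pm)$ does not depend on $\theta$ near $\zeta_\pm$. Let $\tau\in(0,\omega]$ be a zero of $d$, and normalize the two Jost solutions to be the same function $g$. Differentiating the system at $\theta=0$ gives
\[
\partial_\theta d=-\int\eta(H)\,\mathcal K_g\,dx,\qquad\mathcal K_g=3(Ug)^2-\tau^2g^2 .
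\]
At an eigenvalue, $\partial d/\partial(\tau^2)=\|g\|^2$. Hence $\partial_\theta\lambda_j^2=\int\eta(H)\mathcal K_{Y_j}$. With $\varkappa=(\omega^2-\tau^2)^{1/2}$, the function $g$ is asymptotic to a nonzero multiple of $e^{\varkappa x}$ at $-\infty$, and
\[
\mathcal K_g=\left[2(\omega-\varkappa)(\omega-2\varkappa)+o(1)\right]g^2\quad\text{as }x\to-\infty .
\]
For $\tau=\omega$ this shows $\mathcal K_g\not\equiv0$, so a small perturbation achieves (H1).

Next, $\int\mathcal K_{Y_j}=2\lambda_j^2\neq0$, so another small perturbation ensures $\lambda_j^2\neq\frac34\omega^2$, that is $\omega\neq2\varkappa$, for all $j\geq1$. The functions $\mathcal K_{Y_j}$ then have distinct decay rates and are linearly independent. We can therefore choose $\eta_1,\dots,\eta_n$ such that $\theta\mapsto\lambda$ is a local diffeomorphism along the family $(1+\sum\theta_i\eta_i)^2W$. It remains to avoid countably many hyperplanes.
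\end{proof}

\subsection{Hodograph transformation and needle variations}
Assume (H1) and (H2), and fix $\mu\in\cM$ with $\mu\cdot\lambda\neq\omega_+$. Indices $j$ with $\mu_j=0$ play no role and are omitted. Let $\cA$ be the quotient of $\R[z_1,\dots,z_n]$ by the relations $z_j^{\mu_j+1}=0$, and let $\cA_0$ be the ideal of elements without constant term. Elements of $\cA_0$ are nilpotent, so smooth functions act on $\cA$ through their Taylor expansions.

For $\ell\in\R^n$, let $D$ be the derivation of $\cA$ given by $Dz^\alpha=(\alpha\cdot\ell)z^\alpha$. Consider
\begin{equation}\label{eq:alg}
\Psi''+D^2\Psi=W'(\Psi),\qquad\Psi=H+\psi,\quad\psi=\sum_{0<\alpha\leq\mu}\psi_\alpha(x)z^\alpha .
\end{equation}
This is the triangular system $(L-(\alpha\cdot\ell)^2)\psi_\alpha=-G_\alpha$. Here $G_\alpha$ is computed from the unknowns $\psi_\nu$, $\nu<\alpha$, by the first line of \eqref{def:G}.

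Fix $x_0\in\R$, set $\phi_0=H(x_0)$, and fix a nonzero function $\eta\in\cC_c^\infty(0,1)$ with $\eta\geq0$. For small $h>0$ and $\theta$, let
\[
W_{h,\theta}(\phi)=W(\phi)+\theta\,\eta\Big(\frac{\phi-\phi_0}h\Big).
\]
Normalize its kink to equal $H$ for $x\leq x_0$. Define a map $\cT_{h,\theta}(\ell,\cdot)$ of $\cA_0^2$ as follows. Start from Cauchy data $(\psi,\psi')$ at $x_0$, and solve \eqref{eq:alg} for $W_{h,\theta}$ up to the point where its kink equals $\phi_0+h$. Place the resulting data at $H^{-1}(\phi_0+h)$, and solve \eqref{eq:alg} for $W$ back to $x_0$. This map is triangular, and $\cT_{h,0}$ is the identity.

\begin{lemma}\label{le:needle}
The map $\cT$ extends smoothly, in all its variables, to $h=0$, where it is the identity. Moreover,
\[
\partial_h\cT_{h,\theta}|_{h=0}=\sum_{k=0}^{|\mu|+1}a_k(\theta)\,\mathcal V_k .
\]
The maps $\mathcal V_k$ do not depend on $\theta$, and the Taylor series of the functions $a_k$ at $0$ are linearly independent. For a constant $C_\mu\neq0$, with all functions evaluated at $x_0$,
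\[
\mathcal V_{|\mu|+1}=C_\mu\prod_j(H'U\psi_{\ee_j})^{\mu_j}\,(H',H'')\,z^\mu .
\]
\end{lemma}
\begin{proof}
Since $H'>0$, there is a unique $\xi(\phi)\in\cA_0$ such that $\mathsf X=H^{-1}(\phi)+\xi(\phi)$ satisfies $\Psi(\mathsf X)=\phi$. Set $b=\Psi'(\mathsf X)$. The chain rule gives $\partial_\phi\mathsf X=1/b$ and $(D\Psi)(\mathsf X)=-bD\xi$, and then
\[
\Psi''(\mathsf X)=b\,\partial_\phi b,\qquad(D^2\Psi)(\mathsf X)=-D(bD\xi)+bD\xi\,\partial_\phi(bD\xi).
\]
Let $\sigma=\frac12b^2(1+(D\xi)^2)-W(\phi)\in\cA_0$. Equation \eqref{eq:alg} becomes
\begin{equation}\label{hodo}
\partial_\phi\xi=b^{-1}-(2W)^{-\frac12},\qquad\partial_\phi\sigma=D(bD\xi),\qquad b=\Big(\frac{2(W+\sigma)}{1+(D\xi)^2}\Big)^{\frac12}.
\end{equation}
The point is that no derivative of $W$ appears in \eqref{hodo}.

Eliminate the higher derivatives of $\psi$ by \eqref{eq:alg}. Then
\[
\xi_\alpha=-\psi_\alpha/H'+\cdots,\qquad\sigma_\alpha=H'\psi_\alpha'-H''\psi_\alpha+\cdots,
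\]
where the dots are polynomials in $\ell$ and in $\psi_\nu,\psi_\nu'$ with $\nu<\alpha$, absent if $|\alpha|=1$. So $(\psi,\psi')\mapsto(\xi,\sigma)$ is a triangular polynomial diffeomorphism. It depends on $W$ only through its Taylor series at $\phi$. At $\phi_0$ and at $\phi_0+h$ it is therefore the same for $W$ and for $W_{h,\theta}$, and we may compute $\cT$ in the variables $(\xi,\sigma)$.

Expanding $(W+\sigma)^{\pm1/2}$, we write the right-hand side of \eqref{hodo} as
\[
\cF(W,\ell,\xi,\sigma)=\sum_{k=0}^{|\mu|+1}W^{\frac12-k}\cF_k(\ell,\xi,\sigma),
\]
with polynomial maps $\cF_k$. Since $\sigma^{|\mu|}\cA_0=0$,
\[
\cF_{|\mu|+1}=2^{-\frac12}\binom{-1/2}{|\mu|}\big(\sigma^{|\mu|},0\big),\qquad\sigma^{|\mu|}=\frac{|\mu|!}{\mu!}\prod_j\sigma_{\ee_j}^{\mu_j}\,z^\mu .
\]
Put $\phi=\phi_0+hs$, $s\in[0,1]$. Then $\cT$ is the flow in $s$ of $h\cF(W(\phi_0+hs)+\theta\eta(s),\cdot)$, followed by the inverse of the same flow for $\theta=0$. This is smooth across $h=0$, with derivative $\sum a_k\cF_k$ there, where
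\[
a_k(\theta)=\int_0^1\left[(W(\phi_0)+\theta\eta(s))^{\frac12-k}-W(\phi_0)^{\frac12-k}\right]ds .
\]
If $\sum c_ka_k$ has zero Taylor series, then, since $\int\eta^i>0$ for all $i\geq1$, all derivatives of $w\mapsto\sum c_kw^{1/2-k}$ vanish at $W(\phi_0)$. This forces $c_k=0$ for all $k$. Finally, the variation $(z^\mu,0)$ of $(\xi,\sigma)$ corresponds to the variation $-(H',H'')z^\mu$ of $(\psi,\psi')$.
\end{proof}

\subsection{Density of the Fermi golden rule}
\begin{proposition}\label{pr:4}
There exist $x_0$ and $h>0$ such that $W_{h,\theta}$ satisfies $\Gamma_\mu\neq0$ for all sufficiently small $\theta\neq0$.
\end{proposition}
\begin{proof}
If $Lg=\tau^2g$ with $\tau\neq0$ and $g\not\equiv0$, then $(H'Ug)'=-\tau^2H'g$, so the zeros of $Ug$ are simple. We can thus choose $x_0$ such that
\begin{equation}\label{x0}
UJ_+(x_0,\mu\cdot\lambda)\prod_j(UY_j(x_0))^{\mu_j}\neq0 .
\end{equation}
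Consider \eqref{eq:alg} for the potential $W$ on $\R\setminus\{x_0\}$, with the transmission condition
\begin{equation}\label{jump}
(\psi,\psi')(x_0^+)=\cT_{h,\theta}\big(\ell,(\psi,\psi')(x_0^-)\big).
\end{equation}
Brackets will denote jumps at $x_0$.

\emph{Step 1. The components $\alpha<\mu$.} The unknowns are $\ell$ and the $\psi_\alpha$. We require $\cosh(\epsilon x)\psi_\alpha\in H^2(\R\setminus\{x_0\})$ for a small $\epsilon>0$, and $\langle\psi_{\ee_j},Y_j\rangle=1$. If $h=0$ or $\theta=0$, a solution is given by $\ell=\lambda$ and \eqref{def:G}. The linearized system at $h=0$ is triangular. Its diagonal blocks are
\begin{align*}
v&\mapsto\big((L-(\alpha\cdot\lambda)^2)v,[v],[v']\big)&&(|\alpha|\geq2),\\
(v,l)&\mapsto\big((L-\lambda_j^2)v-2\lambda_jlY_j,[v],[v'],\langle v,Y_j\rangle\big)&&(\alpha=\ee_j).
\end{align*}
They are isomorphisms, by (H2) and the simplicity of the eigenvalues. The implicit function theorem gives a solution that is smooth in $(h,\theta)$ near $(0,0)$.

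\emph{Step 2. The component $\mu$.} Since $\mu\cdot\ell>\omega_-$, the equation for $\psi_\mu$ has a unique solution that decays at $-\infty$. Continue it across $x_0$ by \eqref{jump}. With $J=J_+(\cdot,\mu\cdot\ell)$, we have $(\psi_\mu'J-\psi_\mu J')'=G_\mu J$, so
\[
\Gamma(h,\theta):=\lim_{x\to+\infty}(\psi_\mu'J-\psi_\mu J')=\int G_\mu J+[\psi_\mu']J(x_0)-[\psi_\mu]J'(x_0).
\]
This function is smooth near $(0,0)$. Indeed $\mu\cdot\ell\neq\omega_\pm$, $G_\mu$ decays exponentially, and the $\tau$-derivatives of the relevant Jost solutions grow at most polynomially.

Fix $h>0$. By the definition of $\cT$, the restriction of $\psi$ to $x<x_0$ extends to a solution of \eqref{eq:alg} for $W_{h,\theta}$, which is a translate of $\psi$ for large $x$. For $\theta$ small enough, the $\ell_j$ are therefore the internal frequencies of $W_{h,\theta}$, and the components $\alpha<\mu$ are its functions \eqref{def:G}, up to the normalization of the eigenfunctions. Hence $\Gamma(h,\theta)$ equals the coefficient \eqref{def:Gamma} of $W_{h,\theta}$, up to a nonzero factor.

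\emph{Step 3. Differentiation at $h=0$.} At $h=0$, neither the solution nor the linearized system depends on $\theta$. By the chain rule,
\[
\partial_h\Gamma(0,\theta)=\sum_ka_k(\theta)\,\mathfrak l(\mathcal V_k),
\]
where $\mathfrak l$ is a linear form on $\cA_0^2$ independent of $\theta$, and $\mathcal V_k$ is evaluated at the unperturbed solution. A jump in the component $\mu$ does not affect Step 1. Thus $\mathfrak l((H',H'')z^\mu)=H''J-H'J'=-H'UJ$ at $x_0$, and $\mathfrak l(\mathcal V_{|\mu|+1})\neq0$ by \eqref{x0}.

By Lemma~\ref{le:needle}, $\partial_\theta^i\partial_h\Gamma(0,0)\neq0$ for some $i$. So $\partial_\theta^i\Gamma(h,0)\neq0$ for all small $h>0$. For such an $h$, $\Gamma(h,\theta)\neq0$ for all small $\theta\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
By \S\ref{S:open}, $\mathscr G$ is open. Given $W\in\sW$, apply Lemma~\ref{le:lin}, and then Proposition~\ref{pr:4} to each $\mu\in\cM$ in turn. For fixed $h$, $W_{h,\theta}\to W$ in every $\cC^k$ as $\theta\to0$. Each step can therefore be made arbitrarily small, and by \S\ref{S:open} it preserves the finitely many conditions needed from the previous ones. Thus $\mathscr G$ is dense, and Theorem~\ref{th:2} applies to its elements.
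\end{proof}

\section{Necessary and sufficient conditions}
\subsection{One internal mode}
We prove Theorem~\ref{th:3}(1). Suppose that a solution of period $T_0$ converges as in Definition~\ref{def:1}. Then $y(kT_0)$ is bounded, so $\pp(0)$ is a translate of $\HH_{c_+}$. Periodicity gives $c_+=0$, and the solution is stationary. The condition is therefore necessary.

For the converse, we replace Lemma~\ref{le:profile} by an exact Lyapunov--Schmidt reduction. Write $z=re^{i\vartheta}$.

\begin{lemma}\label{le:LS}
There exist $\Lambda(r)$ and $\Psi(z,x)$ satisfying \eqref{P1}--\eqref{P2} for some $\kappa>0$, such that
\[
\cR=\chi g+a(r)Y_0,\qquad g(z,x)=\sum_{k\geq N}g_k(r,x)\cos k\vartheta,
\]
where $g_k$ is a real bounded solution of $Lg_k=k^2\Lambda^2g_k$. The function $g/r$ is $\cC^1$ in $r$, with values in $\cC^2_{\rm loc}$ in $(\vartheta,x)$, and vanishes at $r=0$. Setting now $\cZ^2=\int_0^{2\pi}\!\int\chi g^2$, we have
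\[
\sum_k\|g_k\|_{L^\infty}^2\leq C\cZ^2,\qquad|a|\leq Cr\cZ,\qquad\cZ\leq Cr^2 .
\]
\end{lemma}
\begin{proof}
Let $\|F\|_\epsilon=\|\cosh(\epsilon x)F\|$, with $\epsilon>0$ small. Consider $\tau=k\Lambda$, with $k\geq N$ and $\Lambda$ close to $\lambda_1$. These numbers exceed $\omega$ and stay away from $\omega_\pm$. Given $F$ with $\|F\|_\epsilon<\infty$, there is a unique bounded solution $g$ of $Lg=\tau^2g$ such that $F+\chi g$ is orthogonal to all bounded solutions. The solution $v$ of $(L-\tau^2)v=F+\chi g$ that decays at $-\infty$ then satisfies $\|v\|_\epsilon<\infty$. Both depend smoothly on $\tau$.

For large $\tau$, Gronwall's lemma and Duhamel's formula show that the Cauchy kernel $E(x,x')$ of $L-\tau^2$ satisfies $|\partial_\tau^i(\tau E,\px E)|\leq C(1+|x-x'|)^i$ for $i=0,1$. The solutions with Cauchy data $(1,0)$ and $(0,\tau)$ at $0$ obey the analogous bounds, and their Gram matrix for the weight $\chi$ tends to a positive multiple of the identity. We compute $v$ by integrating from $+\infty$ for $x>0$ and from $-\infty$ for $x<0$. Young's inequality gives, for $i=0,1$ and uniformly in $k$,
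\begin{equation}\label{LS}
\begin{gathered}
\tau\|\partial_\tau^iv\|_\epsilon+\|\partial_\tau^iv'\|_\epsilon+\|(1+|x|)^{-i}\partial_\tau^i(g,g'/\tau)\|_{L^\infty}\leq C\|F\|_\epsilon,\\
\|(g,g'/\tau)\|_{L^\infty}^2\leq C\int\chi g^2 .
\end{gathered}
\end{equation}

Let $\mathcal H$ be the space of functions $F=\sum_{k\geq0}F_k(x)\cos k\vartheta$ such that $\cosh(\epsilon x)F\in H^5(\mathbb T\times\R)$. Apply the above construction to each $F_k$ with $k\geq N$. For $k<N$, invert $L-k^2\Lambda^2$, on the orthogonal complement of $Y_k$ if $k=0,1$. This defines $v=\cS_\Lambda F$ and $\tilde g$ such that
\[
(\Lambda^2\partial_\vartheta^2+L)v=F+\chi\tilde g-\langle F_0,Y_0\rangle Y_0-\langle F_1,Y_1\rangle Y_1\cos\vartheta .
\]
By \eqref{LS} and the equation, $\cS_\Lambda$ gains one derivative, while $\partial_\Lambda=k\partial_\tau$ loses one. So $\cS_\Lambda$ and $\partial_\Lambda\cS_\Lambda$ are uniformly bounded and strongly continuous on $\mathcal H$. Hence $(\Lambda,F)\mapsto\cS_\Lambda F$ is $\cC^1$. Likewise, $(\Lambda,F)\mapsto\tilde g$ is $\cC^1$ with values in $H^4_{\rm loc}\subset\cC^2_{\rm loc}$.

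We look for $\Psi=H+r(2Y_1\cos\vartheta+\psi)$ with $\psi\in\mathcal H$. The function
\[
F(r,\psi)=-r^{-1}\left[W'(\Psi)-W'(H)-W''(H)(\Psi-H)\right]\in\mathcal H
\]
is smooth in $(r,\psi)$ and vanishes for $r=0$. By the implicit function theorem, the system
\[
\psi=\cS_\Lambda F(r,\psi),\qquad2(\lambda_1^2-\Lambda^2)=\langle F_1(r,\psi),Y_1\rangle
\]
has a $\cC^1$ solution $(\psi(r),\Lambda(r))$ issued from $(0,\lambda_1)$. Then $\cR$ has the stated form, with $g=r\tilde g$. The derivatives $\partial_r$ and $r^{-1}\partial_\vartheta$ of $r\psi$ are $O(r)$, which gives \eqref{P1}--\eqref{P2} for small $\kappa$. Last, integrate \eqref{eq:mom} in $\vartheta$. Since $g$ has zero mean and $\px\Psi=H'+O(r)$, we get $|a|\leq Cr\cZ$.
\end{proof}

Let $\ww=(w_1,w_2)$ be the Cauchy data at $t=0$ of $g(S_{\gamma(t-cx)}z,\gamma(x-ct))$. We claim that, for every interval $I$ of length one,
\begin{equation}\label{trace}
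\|w_1\|_{L^2(I)}\leq C\cZ,\qquad\|\chi_Aw_2\|_{H^{-1}}+\|\chi_A\partial_cw_1\|_{H^{-1}}\leq C_A\cZ .
\end{equation}
Indeed, $\Upsilon(t,x)=\sum_k(k\Lambda)^{-1}g_k\sin k(\vartheta+\Lambda t)$ solves $(\pt^2+L)\Upsilon=0$, and $\pt\Upsilon=g(S_tz,x)$. By Parseval's identity, its $H^1$ norm on any unit square is at most $C\cZ$. By the local energy inequality, the same bound holds for $\Upsilon$ and $\nabla\Upsilon$ in $L^2$ of any unit segment of the line $t=-cx$. On this line, the equation expresses $\nabla\pt\Upsilon$ in terms of $W''(H)\Upsilon$ and of tangential derivatives of $\nabla\Upsilon$. This proves \eqref{trace}.

Since $\cR_p=\chi(\gamma x)w_1+aY_0(\gamma x)$, property \eqref{P3} holds. So Lemmas~\ref{le:mod} and \ref{le:center} and Propositions~\ref{pr:1} and \ref{pr:2} apply to the new profile.

We now prove \eqref{eq:third} for this profile. On $|x|\leq2A$, the derivatives of $\ww$ in $(p,x)$ are bounded by $C_A\delta$. As for \eqref{P3}, it follows that along the solution
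\[
\pt\ww=\left(w_2,\ \px^2w_1-W''(H_c)w_1\right)+\dot y\,\px\ww+O(C_A\delta|\ab|).
\]
Together with \eqref{eq:u}, \eqref{bd:a} and \eqref{trace}, this gives
\[
\frac d{dt}\int\chi_A(u_2w_1-u_1w_2)=-\int\mathfrak c\,w_1+\int\chi_A(\Pi b_2-\cR_p)w_1+O(C_A\delta\cQ).
\]
The first term is $O(A^{-1/2}X\cZ)$ by \eqref{comm} and \eqref{trace}. For $c=0$ we have $\int Y_jw_1=0$, so \eqref{trace} yields $|\int\chi_AY_jw_1|\leq(Ce^{-\kappa A}+C_A\delta)\cZ$. Moreover,
\[
\int\chi_A\cR_pw_1=\gamma^{-1}Z^2+O(\delta\cZ^2),\qquad Z(p)^2:=\int\chi(x)\,g(S_{-cx}z,x)^2\,dx .
\]
Therefore $\int_0^TZ^2\leq CA^{-1/2}\int_0^T\cQ+\cO$.

It remains to compare $Z$ and $\cZ$. We have $\int_0^{2\pi}Z^2\,d\vartheta=\cZ^2$, and both functions are Lipschitz in $p$ with constant $C\delta$. On a time interval $I$ of length $4\pi/\lambda_1$, $p$ stays within $C\int_I|\ab|$ of a solution of $\dot c=0$, $\dot z=\Xi$, along which $\vartheta$ makes a full turn. Hence $\int_I\cZ^2\leq C\int_I(Z^2+\delta^2|\ab|^2)$. Summing over such intervals proves \eqref{eq:third}.

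If $\cZ(z)=0$ for some small $z\neq0$, then $\cR=0$ and $\Psi(S_tz,x)$ is a wobbling kink at distance $O(|z|)$ from $\HH$. Under the condition in Theorem~\ref{th:3}(1), $\cZ$ therefore vanishes only at $z=0$ in a neighborhood of the origin. Asymptotic stability follows as in \S\ref{S:end}.

\subsection{Square integrability of the local norm}
We prove Theorem~\ref{th:3}(2). The condition is sufficient by Theorem~\ref{th:2}. Conversely, assume \eqref{bd:yc}--\eqref{bd:int} with $N=1$. Let $v$ solve $(\pt^2+L)v=0$, with $\vv=(v,\pt v)\in H^1\times L^2$. The solution of \eqref{eq:W} with data $\HH+\epsilon\vv(0)$ equals $\HH+\epsilon\vv+o(\epsilon)$ in $H^1\times L^2$, on bounded time intervals.

The quantity $\frac12((\px\phi)^2-(\pt\phi)^2)-W(\phi)$ vanishes on every moving kink. For our solution it equals $\epsilon H'Uv+o(\epsilon)$ in $L^1_{\rm loc}$. Letting $\epsilon\to0$ in \eqref{bd:int} with $R=2$, we get
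\begin{equation}\label{linear}
\int_0^\infty\|Uv\|_{L^1(-1,1)}^2\,dt\leq C\|\vv(0)\|_0^2 .
\end{equation}
Suppose that $Lg=\tau^2g$ has a real bounded solution $g\neq0$, with $0<\tau\leq\omega$. Then $g'$ decays exponentially and $Ug\not\equiv0$ on $(-1,1)$. For large $B$, the function $v_B=\cos(\tau t)\chi_Bg$ satisfies $\|(\pt^2+L)v_B\|\leq CB^{-3/2}$. Let $v$ be the exact solution with the same data. The energy estimate gives $\|U(v-v_B)\|\leq CtB^{-3/2}$. So the left-hand side of \eqref{linear} is at least $B^{3/2}/C$, whereas its right-hand side is at most $CB$. This contradiction shows that $n=0$ and that (H1) holds.

\section{Applications}
\subsection{A lower bound on the transformed potential}\label{S:V}
\begin{corollary}\label{cor:V}
Assume \eqref{on:W}. If $V=-W(\log W)''$ is not constant and $V\geq\omega^2$ on $(\zeta_-,\zeta_+)$, then $H$ is asymptotically stable.
\end{corollary}
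\begin{proof}
We have $UU^*=-\px^2+V(H)$. Let $g\neq0$ be a real bounded solution of $Lg=\tau^2g$, with $0<\tau\leq\omega$. Then $h=Ug$ is bounded, nonzero, and solves $h''=(V(H)-\tau^2)h$. So $h^2$ is convex and bounded, hence constant. This forces $V\equiv\tau^2$, a contradiction. Thus $n=0$ and (H1) holds.
\end{proof}

Since $V(\zeta_\pm)=\omega_\pm^2$, the repulsivity condition of \cite{KMMV} implies $V\geq\omega^2$. The converse is false. For the $\phi^8$ potential $W=(\phi^2-1)^2(\phi^2-m^2)^2$ on $(-1,1)$, with $m>1$, one finds
\[
V-\omega^2=4(\phi^2-1)\left[2\phi^4+(1-m^2)\phi^2+m^4-5m^2+2\right].
\]
The bracket is convex in $\phi^2$, so its sign only needs to be checked at $\phi^2=0$ and $\phi^2=1$. The odd kink is thus asymptotically stable for $1<m^2\leq\frac12(5+\sqrt{17})$. The range in \cite[Theorem 5]{KMMV} is $1<m^2\leq2+\sqrt3$.

\subsection{Models close to the \texorpdfstring{$\phi^4$}{phi4} model}
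\begin{theorem}\label{th:4}
Let $\zeta_\pm=\pm1$. The potential $W_4=\frac12(1-\phi^2)^2$ has a neighborhood in $\sW$ in which every kink without threshold resonance is asymptotically stable.
\end{theorem}

This includes the perturbations for which the resonance of the $\phi^4$ kink becomes a second internal mode, a case left open in \cite{CLY}.

\begin{proof}
For $W_4$ we have $H=\tanh x$, $W_4'''(H)=12H$, $\omega=2$ and $\lambda_1=\sqrt3$. The internal mode is a multiple of $\mathsf Y_1=H\sech x$, and the resonance is $\mathsf Y_2=3H^2-1$. For $\tau^2=4+k^2$, the Jost solution $J_+$ is a multiple of
\[
J=e^{ikx}(3H^2-3ikH-1-k^2).
\]
Consider a sequence of potentials that satisfy (H1) and tend to $W_4$. As in \S\ref{S:open}, one internal frequency tends to $\sqrt3$ and any other tends to $2$. In the latter case the eigenfunction is a multiple of both Jost solutions. Suitably normalized, it converges locally to $\mathsf Y_2$ and is positive outside a fixed interval. Two such functions cannot be orthogonal. Hence, far enough in the sequence, $n\leq2$, $\cM=\{|\mu|=2\}$ and (H2) holds.

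The function $G_{\ee_i+\ee_j}$ is a multiple of $W'''(H)Y_iY_j$. With the above normalization, $G_\mu J_+$ decays exponentially at a uniform rate, except when $\mu=2\ee_2$. In that case it also contains, on each half-line, terms $e^{(-\nu+ik)|x|}$ with $\nu\to0^+$ and $k$ bounded away from $0$. Up to nonzero factors, the coefficients $\Gamma_\mu$ therefore converge to the following integrals, the last being an Abel limit:
\begin{align*}
\int H\mathsf Y_1^2J&=\frac{k^2(k^2+4)(k^2-2)}{48}\,\frac{i\pi}{\sinh(\pi k/2)},&k^2&=8,\\
\int H\mathsf Y_1\mathsf Y_2J&=\frac{(k^2+1)(17-k^4)}{16}\,\frac{\pi}{\cosh(\pi k/2)},&k^2&=3+4\sqrt3,\\
\int H\mathsf Y_2^2J&=\frac{128+80k^2-3k^6}{16}\,\frac{i\pi}{\sinh(\pi k/2)},&k^2&=12 .
\end{align*}
To compute them, set $P_j=\int H^je^{ikx}$ and $Q_j=\int H^je^{ikx}\sech x$. Then $P_0=0$, $P_1=i\pi/\sinh(\pi k/2)$ and $Q_0=\pi/\cosh(\pi k/2)$. Integration by parts gives
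\[
jP_{j+1}=jP_{j-1}+ikP_j,\qquad(j+1)Q_{j+1}=jQ_{j-1}+ikQ_j .
\]
None of the three integrals vanishes. So (H3) holds far enough in the sequence, and Theorem~\ref{th:2} applies.
\end{proof}

\end{document}
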